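\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\cP}{\mathbb{CP}}
\newcommand{\rP}{\mathbb{RP}}
\newcommand{\C}{\mathcal C}
\newcommand{\A}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\si}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}{\mathfrak n}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Secant conditions and total reality]
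{Secant conditions and total reality\\ on curves of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Eremenko, Gabrielov, M.~Shapiro and Vainshtein proved that a rational
function of degree $d$ which takes equal values at the two ends of each of
$2d-2$ disjoint real arcs is real up to a M\"obius transformation. Ekedahl,
B.~Shapiro and M.~Shapiro asked for an extension to higher genus. We obtain
one for linear series of any dimension, with arbitrary Schubert conditions, on
any real curve. The total codimension of the secant conditions which a complex
linear series satisfies on disjoint real arcs is at most the degree of its
Wronskian, and equality forces the series to be real. We also show that this
bound is attained, in all large degrees, on every real curve with a real point.
\end{abstract}

\maketitle

\section{Introduction}

According to the conjecture of B.~and M.~Shapiro, a rational curve in
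projective space with only real flattening points becomes real after a
projective change of coordinates. This was proved by Eremenko and Gabrielov
\cite{EG} for rational functions and by Mukhin, Tarasov and Varchenko
\cite{MTV} in general; see also \cite{LP}. The statement has been extended in
two directions.

The first, proposed by Ekedahl, B.~Shapiro and M.~Shapiro \cite{ESS}, replaces
the line by a real curve of genus $g$. For meromorphic functions of degree $d$
with real simple critical points and distinct critical values, reality was
established for $d\le3$ in \cite{ESS}, for $d=4$ in \cite{DEISS}, and for
$g>\frac14d^2+O(d)$ in \cite{De}. Further cases are treated in the recent paper
\cite{Sh}. The second direction keeps $g=0$ and spreads each critical point
into a group of real points. Its prototype is the following result.

\begin{theorem}[see Theorem $1'$ of \cite{EGSV}]\label{th:EGSV}
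Let $A_1,\dots,A_q$ be finite sets with at least two elements each, lying in
pairwise disjoint closed arcs of $\rP^1$, and let $\sum(|A_a|-1)=2d-2$. A
rational function of degree $d$ which is constant on every $A_a$ is real up to
a M\"obius transformation.
\end{theorem}

The analogues for Grassmannians and for flag varieties are Sottile's secant
conjecture \cite{Sec} and the monotone secant conjecture \cite{Mon}. Karp and
Purbhoo \cite{KP} proved the secant conjecture for conditions of codimension
one.

\medskip
Our aim is to carry out both extensions at once, as asked in
\cite[Problem~4]{ESS}. The proof of Theorem~\ref{th:EGSV} constructs as many
real solutions as there are complex ones. In genus $g$ the corresponding
problem for functions has $3g$ more conditions than parameters, so no such
count is available.

Let us fix the terminology. Throughout, $(\C,\si)$ is a compact connected
Riemann surface of genus $g$ with an antiholomorphic involution whose fixed set
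$\C_\si$ is nonempty. The points of $\C_\si$ are called \emph{real}. An
\emph{arc} is a point or a closed interval in $\C_\si$; a whole oval is not an
arc.

\begin{definition}
A \emph{linear series} is a subspace $V\subset H^0(\C,L)$ of dimension
$n\ge1$, where $L$ is a complex line bundle of degree $d$. Base points are
allowed. The Wronskian of $V$ has
\[
N=nd+n(n-1)(g-1)
\]
zeros, counted with multiplicity; these are the \emph{flattening points}. Let
$L^\dagger$ be the holomorphic line bundle whose fibre at $x$ is the conjugate
of $L_{\si x}$. A section $s$ of $L$ gives a section $s^\dagger$ of
$L^\dagger$, and $\dv s^\dagger=\si(\dv s)$. The series is \emph{real} if some
isomorphism $L^\dagger\to L$ carries $V^\dagger$ onto $V$.
\end{definition}

For a series without base points, reality means that the associated map
$\C\to\cP^{n-1}$ commutes with conjugation in suitable coordinates.

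\begin{definition}
The \emph{secant weight} of $V$ on an arc $I$ is
\[
w(V,I)=\max\sum_{i=1}^n\bigl(\deg D_i-(i-1)\bigr).
\]
The maximum is taken over all bases $e_1,\dots,e_n$ of $V$ and all divisors
$0\le D_1\le\dots\le D_n$ supported on $I$ such that $\dv e_i\ge D_i$.
\end{definition}

In the language of Schubert calculus, $w(V,I)$ is the largest codimension of a
condition which $V$ satisfies with respect to a flag secant along $I$. If $I$
is a point, it is the order of the Wronskian at that point. The question of
\cite{ESS}, in arbitrary dimension, now reads as follows.

\begin{problem}\label{pr:main}
Suppose that the secant weights of a linear series on some pairwise disjoint
arcs add up to $N$. Must the series be real?
\end{problem}

Our main result gives an affirmative answer. The bundle $L$ is not assumed to
be real, and no genericity is required.

\begin{theorem}\label{th:main}
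For every linear series $V$ on $(\C,\si)$ and all pairwise disjoint arcs
$I_1,\dots,I_q$,
\[
w(V,I_1)+\dots+w(V,I_q)\le N.
\]
If equality holds, then $V$ is real.
\end{theorem}

\begin{corollary}\label{cor:fun}
Let $f$ be a meromorphic function of degree $d\ge1$ on $(\C,\si)$. Let
$A_1,\dots,A_q$ be nonzero effective divisors supported on pairwise disjoint
arcs, each contained in a fibre of $f$ counted with multiplicities. Then
$\sum(\deg A_a-1)\le 2d-2+2g$. In the case of equality $f$ is real up to a
M\"obius transformation.
\end{corollary}

When all the arcs are points, Theorem~\ref{th:main} specializes to the total
reality statement of \cite[Problems 1 and 3]{ESS}.

\begin{corollary}\label{cor:flat}
A linear series with only real flattening points is real.
\end{corollary}

There is also a version for flags. Let
$V=W_0\supsetneq W_1\supsetneq\dots\supsetneq W_k\ne0$, and let $F$ be the
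dimension of the variety of flags of this type in $V$.

\begin{theorem}\label{th:flag}
Let $I_1,\dots,I_q,J$ be pairwise disjoint arcs. Let $J_1,\dots,J_m$ be
disjoint subarcs of $J$, listed in their order along $J$, and let
$1\le t_1\le\dots\le t_m\le k$. Then
\[
\sum_{a=1}^q w(V,I_a)+\sum_{b=1}^m w(W_{t_b},J_b)\le N+F .
\]
If equality holds, then $W_0,\dots,W_k$ are all real.
\end{theorem}

For $g=0$ put $H=H^0(\cP^1,\cO(d))$. A \emph{secant flag} along $I$ is a flag
$H\supset H(-x_1)\supset H(-x_1-x_2)\supset\cdots$ with all $x_i\in I$,
repetitions being allowed. It is dual to the flag spanned by the corresponding
points of the rational normal curve. Here $N+F$ is the dimension of the variety
of flags $W_\bullet$ in $H$, and the two theorems specialize to the conjectures
of \cite{Sec} (the case $k=0$) and \cite{Mon}.

\begin{corollary}\label{cor:zero}
Let $g=0$, and take arcs and indices as in Theorem~\ref{th:flag}. Impose a
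Schubert condition on $V$ with respect to a secant flag along each $I_a$, and
one on $W_{t_b}$ with respect to a secant flag along each $J_b$. If the
codimensions add up to $N+F$, then the intersection is transverse and all its
points are real.
\end{corollary}

Since the problem is overdetermined in positive genus, one has to ask on which
curves equality occurs at all. Osserman \cite{Os} used degeneration to obtain
real series with prescribed real ramification on suitably chosen curves. On a
fixed curve, Ancona \cite{An} showed that real functions with only real
critical points are exponentially rare. We prove that they always exist. Adapting
the terminology of \cite{KS}, call a real series \emph{maximally inflected} if
all zeros of its Wronskian are real and simple.

\begin{theorem}\label{th:exist}
For every $(\C,\si)$ and every $n\ge2$ there is $d_0$ such that each real line
bundle of degree at least $d_0$ carries a maximally inflected series with
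$\dim V=n$. This series has no base points. It can be chosen to define a
function with distinct critical values if $n=2$, and an embedding if $n\ge4$.
\end{theorem}

Thus the inequality of Theorem~\ref{th:main} is sharp on every curve. The next
example shows that in no genus can the threshold for reality be lowered by two;
compare \cite[Problem~2]{ESS}.

\begin{proposition}\label{pr:example}
For every $g$ there are a real curve of genus $g$ and a function of degree $4$
on it which has exactly two non-real critical points, both simple, and is not
real up to a M\"obius transformation.
\end{proposition}

\begin{remark}
To prove Theorem~\ref{th:main} we show that an excess of secant conditions
would produce a nonzero harmonic family $Y$ of antilinear operators on $V$, for
which $\tr Y^2$ violates the maximum principle. The argument uses the inequality
$\tr X^2\ge0$ for antilinear $X$ of rank one, and separation of $z$ from
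$\bar z$ in the case of equality. Dimakis and Wentworth \cite{DW} used these two
devices to extend a theorem of Faltings \cite{Fa} to real opers of higher rank.
In the proof of Theorem~\ref{th:exist}, periods are removed in the manner of
Gunning and Narasimhan \cite{GN}, and zeros of the Wronskian are split off one
at a time as in \cite{EG2}. None of the reality theorems quoted above is used.
\end{remark}

All the proofs are given in \S\ref{sc:proofs}, in the order of the statements.
Some comments and open questions are collected in \S\ref{sc:remarks}.

\section{Proofs}\label{sc:proofs}

We first compare $L$ with $L^\dagger$. Put $\eps=1$ if these bundles are
isomorphic and $\eps=0$ otherwise.

\begin{lemma}\label{lm:flat}
The bundle $L^\dagger\otimes L^{-1}$ has a flat Hermitian metric whose local
system $\Lambda$ of flat sections has the following properties.
\begin{enumerate}
\item The map $\si$ lifts to a complex linear isometric involution of $\Lambda$
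which is the identity on the stalks over $\C_\si$.
\item The anti-invariant part $H^1(\C,\Lambda)^-$ has dimension $g-1+\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a $\si$-invariant conformal metric on $\C$ and a Hermitian metric on $L$
whose curvature is a constant multiple of the area form. The metric
$|s^\dagger|(x)=|s|(\si x)$ on $L^\dagger$ has the same curvature, so the
induced metric on $L^\dagger\otimes L^{-1}$ is flat. Its flat sections are the
holomorphic sections of locally constant norm.

If $\mu\ne0$ is a flat section near $x$, then $\mu^\dagger$ is a section of
$L\otimes(L^\dagger)^{-1}$ near $\si x$ with the same norm. The rule
$\mu\mapsto|\mu|^2/\mu^\dagger$ is therefore a complex linear isometric
involution of $\Lambda$ covering $\si$. Near a real point $x$ write
$\mu=h\,s^\dagger/s$, with $s$ a local frame of $L$. Then
$(\mu\mu^\dagger)(x)=|h(x)|^2=|\mu|^2$, which proves (1).

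Triangulate the bordered surface $\C/\si$ finely and lift the triangulation to
$\C$. By (1), the complex of anti-invariant cochains with coefficients in
$\Lambda$ has Euler characteristic $\frac12(\chi(\C)-\chi(\C_\si))=1-g$. The
system $\Lambda$ is trivial exactly when $\eps=1$, because the logarithm of the
norm of a global holomorphic frame is harmonic and hence constant. So $H^0$ and
$H^2$ both have dimension $\eps$. The first is invariant by (1), and the second
is anti-invariant since $\si$ reverses orientation. This gives (2).
\end{proof}

When $\eps=1$ we fix a global flat section $\mu$ of norm one. Then
$\mu\mu^\dagger=1$, so $\tau s=s^\dagger/\mu$ is an antilinear involution of
$H^0(\C,L)$. The series $V$ is real if and only if $\eps=1$ and $\tau V=V$. In
this case it has a basis fixed by $\tau$.

Let $\A$ be the complex vector space of antilinear maps $V\to V$. In a basis
$e_1,\dots,e_n$ write $Xe_j=\sum_iX_{ij}e_i$. We call $X$ \emph{triangular} in
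this basis if $X_{ij}=0$ for all $i\le j$. The formula
\[
\langle X,X'\rangle=\tr(XX')=\sum_{i,j}X_{ij}\overline{X'_{ji}}
\]
defines a Hermitian form on $\A$ which does not depend on the basis. It is
indefinite for $n\ge2$, but it is nonnegative on maps of rank one:
\begin{equation}\label{eq:rank}
X_{ij}=a_ib_j\quad\Longrightarrow\quad
\langle X,X\rangle=\Bigl|\sum_i a_i\overline{b_i}\Bigr|^2 .
\end{equation}
As $\Lambda$ is unitary, the form is also defined on the fibres of
$\Lambda\otimes\A$. We let $\si$ act on this local system through the first
factor.

Let $K$ be the canonical bundle. To a meromorphic section $\al=\sum\al_ie_i$ of
$K\otimes L^{-1}\otimes V$ we attach the meromorphic $1$-form $\eta$ with
values in $\Lambda\otimes\A$ given by
\[
\eta(v)=v^\dagger\,\al,\qquad\text{that is,}\qquad
\eta_{ij}=\al_i\,e_j^\dagger .
\]
Its values have rank at most one.

Fix a finite family of disjoint oriented arcs, and let $\Omega$ be the
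complement of their union. It is connected and contains real points. Near each
arc we trivialize $\Lambda$ by a flat section of norm one, using $\mu$ if
$\eps=1$. The residues of $\eta$ on the arcs then become elements of $\A$. They
depend only on the principal part of $\al$.

\begin{definition}
A principal part $\al$ supported on the arcs is \emph{admissible} if the
following holds for every arc $J$ of the family.
\begin{itemize}
\item[(A1)] $\sum_{x\in J}\res_x\eta=0$.
\item[(A2)] For each $x\in J$ there are a basis $e_1,\dots,e_n$ of $V$ and
integers $0\le p_1\le\dots\le p_n$ such that $\ord_xe_i\ge p_i$,
$\ord_x\al_i\ge-p_i$, and the map
\[
Z(x)=\sum_{y\in J,\ y<x}\res_y\eta
\]
is triangular in this basis.
\end{itemize}
\end{definition}

The restriction $H^1(\C,\Lambda\otimes\A)\to H^1(\Omega,\Lambda\otimes\A)$ is
injective, and its image consists of the classes with zero integral around
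every arc. Hence, if $\al$ is a global meromorphic section with admissible
principal part, then $\eta$ defines a class in $H^1(\C,\Lambda)\otimes\A$. We
denote the anti-invariant component of this class by
$\Pi(\al)\in H^1(\C,\Lambda)^-\otimes\A$. The central step is the following.

\begin{proposition}\label{pr:vanish}
If a global meromorphic section $\al$ has admissible principal part and
$\Pi(\al)=0$, then $\al=0$.
\end{proposition}

\begin{proof}
By assumption $\eta-\si^*\eta=dY$ for a smooth section $Y$ of the flat bundle
$\Lambda\otimes\A$ over $\Omega$. Replacing $Y$ by $\frac12(Y-\si^*Y)$, we may
assume that $\si^*Y=-Y$. By Lemma~\ref{lm:flat}(1), $Y$ then vanishes at the
real points of $\Omega$. Consider the $\si$-invariant real function
\[
u=\langle Y,Y\rangle .
\]
The form $\partial Y=\eta$ is holomorphic and the form
$\bar\partial Y=-\si^*\eta$ is antiholomorphic. Both have values of rank at
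most one. In a local coordinate and a flat unit frame we therefore have
$Y_{z\bar z}=0$ and, by \eqref{eq:rank},
\begin{equation}\label{eq:sub}
u_{z\bar z}=\langle Y_z,Y_z\rangle+\langle Y_{\bar z},Y_{\bar z}\rangle
\ge\langle Y_z,Y_z\rangle\ge0 .
\end{equation}
So $u$ is subharmonic on $\Omega$.

We claim that $u$ tends to zero at each point $x$ of each arc $J$. Take a thin
$\si$-invariant disc $U$ around $J$ which $\C_\si$ cuts into two halves. By
symmetry it suffices to work in one half $U^+$. There
\[
Y(z)=\int_\gamma\eta-\int_{\si\gamma}\eta ,
\]
where $\gamma$ runs in $U^+$ from a real point preceding $J$ to $z$. By the
residue theorem, the boundary value of $Y$ at the real points immediately
preceding $x$ is $\pm2\pi\sqrt{-1}\,Z(x)$.

Use the basis provided by (A2), and a coordinate $z$ centred at $x$ in which
$\si$ is conjugation. Let $i\le j$ and put $p=p_j-p_i\ge0$. Since $x$ is real,
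$\ord_xe_l^\dagger=\ord_xe_l$ for all $l$. Therefore
\[
\ord_x\eta_{ij}\ge p,\qquad \ord_x\eta_{ji}\ge-p .
\]
Let $G$ be the primitive of $\eta_{ij}$ which vanishes at $x$. Near $x$ in
$U^+$, the difference between $Y_{ij}$ and $G(z)-G(\bar z)$ is constant. The
constant is zero because $Z(x)_{ij}=0$. Hence $Y_{ij}=O(|z|^{p+1})$. The
gradient of $Y_{ji}$ is $O(|z|^{-p})$, and integration along rays gives
$Y_{ji}=O(|z|^{-p})$. It follows that
$u=\sum_{i,j}Y_{ij}\overline{Y_{ji}}=O(|z|)$, as claimed.

Extend $u$ by zero to a continuous function on $\C$. If its maximum is
positive, it is attained in $\Omega$. If its maximum is zero, it is attained at
the real points of $\Omega$. In both cases $u$ is constant by the strong maximum
principle, and \eqref{eq:sub} gives $\langle Y_z,Y_z\rangle\equiv0$.

Finally, work near a real point of $\Omega$, in a coordinate in which $\si$ is
conjugation. A local frame of $L$ represents $\al_i$ and $e_i$ by holomorphic
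functions $a_i(z)$ and $e_i(z)$. The conjugate frame represents $e_i^\dagger$
by $\overline{e_i(\bar z)}$. By \eqref{eq:rank}, the identity
$\langle Y_z,Y_z\rangle\equiv0$ says that $\sum_ia_i(z)e_i(\bar z)\equiv0$.
Comparing Taylor coefficients, we get $\sum_ia_i(z)e_i(\zeta)=0$ for
independent $z$ and $\zeta$. The $e_i$ are linearly independent, so all the
$a_i$ vanish.
\end{proof}

For $\varphi\in\Hom(V,H^0(\C,L))$ write $\varphi(\al)=\sum_i\al_i\,\varphi(e_i)$.
This is a scalar meromorphic $1$-form, independent of the basis.

\begin{proposition}\label{pr:count}
Let $P$ be a finite-dimensional vector space of admissible principal parts, and
let
\[
T=\Bigl\{\varphi\in\Hom(V,H^0(\C,L)):\ \sum_x\res_x\varphi(\al)=0
\ \text{ for all }\al\in P\Bigr\}.
\]
Then
\begin{equation}\label{eq:count}
\dim P+\dim T\le N+\eps n^2 .
\end{equation}
Moreover $\dim P\le N$, and $\dim P=N$ is possible only if $V$ is real.
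\end{proposition}

\begin{proof}
Let $E$ be the space of global meromorphic sections $\al$ whose principal part
lies in $P$. Serre duality gives an exact sequence
\[
0\to H^0(KL^{-1})\otimes V\to E\to P\to H^1(KL^{-1})\otimes V\to T^*\to0 .
\]
By the Riemann--Roch theorem, $\dim E=n(g-1-d)+\dim P+\dim T$. The linear map
$\Pi$ is injective on $E$ by Proposition~\ref{pr:vanish}. Hence
$\dim E\le n^2(g-1+\eps)$ by Lemma~\ref{lm:flat}, which is \eqref{eq:count}.

The inclusion $\iota:V\to H^0(\C,L)$ belongs to $T$, since $\iota(\al)$ has no
poles by (A2). If $\eps=0$, this gives $\dim P\le N-1$. If $\eps=1$, then by
(A1) the space $T$ also contains $\Hom(V,\tau V)$, which has dimension $n^2$.
Thus $\dim P\le N$. Equality forces $\iota\in\Hom(V,\tau V)$, that is,
$V=\tau V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
For the arc $I_a$ choose a basis $e_i$ and divisors $D_i$ which realize
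$w(V,I_a)$. Consider the principal parts $\al=\sum\al_ie_i$ on $I_a$ in which
$\al_i$ has polar divisor at most $D_i$. They form a space of dimension
$\sum\deg D_i$. For $i\le j$ we have $\dv e_j^\dagger\ge\si D_j=D_j\ge D_i$, so
$\eta_{ij}$ has no poles on $I_a$. All residues of $\eta$ are therefore
triangular, and (A2) holds with $p_i$ equal to the multiplicity of $x$ in
$D_i$.

For the same reason, (A1) imposes at most $n(n-1)/2$ linear conditions. The
subspace $P_a$ which they define consists of admissible principal parts, and
\[
\dim P_a\ge\sum_i\deg D_i-\frac{n(n-1)}2=w(V,I_a).
\]
It remains to apply Proposition~\ref{pr:count} to $P=\bigoplus_aP_a$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:fun} and \ref{cor:flat}]
The pencil $V$ defining $f$ has $N=2d-2+2g$. Take $D_1=0$ and $D_2=A_a$, and
let $e_2$ cut out the fibre containing $A_a$. This shows that the weight of $V$
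on the corresponding arc is at least $\deg A_a-1$, so Corollary~\ref{cor:fun}
follows from Theorem~\ref{th:main}. For Corollary~\ref{cor:flat}, take the
flattening points as the arcs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:flag}]
We use the family $I_1,\dots,I_q,J$ and keep the spaces $P_a$. Fix $b$ and put
$W=W_{t_b}$. The construction of $P_a$, applied to the series $W$ and the arc
$J_b$, gives a space $Q_b$ of $W$-valued principal parts with
$\dim Q_b\ge w(W,J_b)$. We regard them as $V$-valued. The sum $X_b\in\A$ of the
residues of $\eta$ on $J_b$ then maps $V$ into $W$ and vanishes on $W$. It
therefore lies in the $F$-dimensional space
\[
\nn=\{X\in\A:\ XW_t\subset W_{t+1}\text{ for }0\le t\le k\},\qquad W_{k+1}=0 .
\]
Let $Q=\bigoplus_bQ_b$, and define $\rho:Q\to\nn$ by $\rho(\al)=\sum_bX_b$.

The elements of $\ker\rho$ satisfy (A1) on $J$. Let us check (A2) at a point
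$x\in J_b$. Extend the chosen basis of $W_{t_b}$ to a basis of $V$ in which each
of $W_0,\dots,W_{t_b}$ is spanned by a final segment, and assign the zero
divisor to the added vectors. As before, all residues on $J_b$ are triangular
in this basis. If $c<b$, then $t_c\le t_b$, so $W_{t_c}$ is spanned by a final
segment and $X_c$ is triangular too. Hence $Z(x)$ is triangular, and (A2) holds.
At the other points of $J$, use any basis adapted to the whole flag in this way,
with all $p_i=0$.

We can now apply Proposition~\ref{pr:count} to
$P=\bigoplus_aP_a\oplus\ker\rho$. Since $\rho$ has rank at most $F$, we obtain
the inequality. In the case of equality, $\dim P=N$, the series $V$ is real, and
$\rho$ is surjective. In the frame $\mu$ we then have $\eta(\tau v)=v\,\al$, so
\begin{equation}\label{eq:trace}
\tr\bigl(\rho(\al)\,\tau\varphi\bigr)=\sum_x\res_x\varphi(\al)
\qquad\text{for }\al\in Q,\ \varphi\in\End V .
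\end{equation}
For $\varphi=\mathrm{id}$ the form $\varphi(\al)$ has no poles. Thus
$\tr(X\tau)=0$ for all $X\in\nn$. Take $Xv=\overline{\ell(v)}\,e$, where
$e\in W_t$ and $\ell$ is a linear form vanishing on $W_t$. We get
$\ell(\tau e)=0$. Hence $\tau W_t=W_t$ for every $t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zero}]
A Schubert condition on a subspace $W$ with respect to a secant flag asks for a
basis with $e_i\in H(-D_i)$, where $D_i=x_1+\dots+x_{k_i}$ and
$0\le k_1<k_2<\cdots$. Its codimension is $\sum(k_i-i+1)$. At a point of the
intersection we therefore have equality in Theorem~\ref{th:flag}. The point is
real, and these bases and divisors realize the weights. In particular each
subspace lies in the open cell of its Schubert variety. Build $P$ from these
data. Since $\dim P=N$, inequality \eqref{eq:count} gives $T=\End V$.

A tangent vector to the flag variety is represented by a map $\varphi:V\to H$,
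taken modulo the endomorphisms of $V$ which preserve the flag. It is tangent to
the above cell when $\varphi(e_i)\in H(-D_i)+W$ for all $i$. Let $\al$ belong to
the corresponding space $P_a$ or $Q_b$. The product of $\al_i$ with an element
of $H(-D_i)$ has no poles, and its product with an element of $W=\tau W$ has
residue sum zero. Hence $\sum\res\varphi(\al)=0$.

A vector tangent to all the cells is thus represented by some
$\varphi\in T=\End V$ for which both sides of \eqref{eq:trace} vanish on $Q$.
As in the preceding proof, this gives $\tau\varphi W_t\subset W_t$ for all $t$.
So $\varphi$ preserves the flag, and the tangent vector is zero.
\end{proof}

We turn to Theorem~\ref{th:exist}, whose proof is independent of the above. A
real line bundle is the bundle of a $\si$-invariant divisor. We use two known
results.
\begin{itemize}
\item[(S)] Every $\si$-invariant divisor of sufficiently large degree is
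linearly equivalent to an effective divisor supported on $\C_\si$
\cite[Theorem~2.7]{Sc}.
\item[(M)] Let $X\subset\C$ be compact with empty interior, and let
$B\subset\C\setminus X$ be a finite set which meets every component of
$\C\setminus X$. Then every continuous function on $X$ is a uniform limit of
meromorphic functions on $\C$ with poles in $B$. This combines the Mergelyan
and Runge theorems for Riemann surfaces \cite{Bi,BS}.
\end{itemize}

\begin{lemma}\label{lm:move}
Let $D=\sum_{i=1}^sm_ix_i$, with distinct real points $x_i$, nonzero integers
$m_i$, and $s>2g-2$.
\begin{enumerate}
\item Without changing the class of $D$, one can replace each $m_ix_i$ by
$|m_i|$ distinct real points arbitrarily close to $x_i$, taken with the sign of
$m_i$.
\item If $\deg D=0$, an arbitrarily small displacement of the $x_i$ along
$\C_\si$ makes the class of $D$ a torsion class.
\end{enumerate}
\end{lemma}

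\begin{proof}
No nonzero holomorphic differential vanishes at all the $x_i$. Hence the map
$(y_i)\mapsto[\sum m_iy_i]$ from $\C_\si^s$ to the real part of the Picard
variety is a submersion at $(x_i)$. For (1), use real local coordinates to
replace $m_iy_i$ by the points $y_i+lt$ with $0\le l<|m_i|$. For small $t\ne0$
the implicit function theorem gives $y_i$ near $x_i$ for which the class is
$[D]$. Part (2) holds because the real part of the Jacobian is a compact
abelian Lie group, in which torsion points are dense.
\end{proof}

We shall repeatedly use the following observation. If a nonconstant real
function $\psi$ has only simple real poles, then for small real $c\ne0$ the
zeros of $1+c\psi$ are simple and real, one near each pole of $\psi$. Different
values of $c$ give disjoint sets of zeros.

\begin{proposition}\label{pr:form}
There is a real meromorphic differential $\theta$ with more than $2g$ poles
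such that all its zeros and poles are real and simple, and all its periods are
purely imaginary.
\end{proposition}

\begin{proof}
By (S), the canonical class contains a divisor supported on $\C_\si$, not
necessarily effective. By the Riemann--Roch theorem there is a real function
$\psi$ with exactly $2g+1$ poles, all real and simple. Add the divisor of
$(1+c\psi)/(1-c\psi)$ for a small $c\neq0$, and apply Lemma~\ref{lm:move}(1).
We obtain a real differential $\theta_0$ with all the required properties
except the last one.

The surface $S=\C/\si$ has nonempty boundary and Euler characteristic $1-g$.
Choose in its interior a wedge $\Gamma$ of $g$ smooth loops
$\gamma_1,\dots,\gamma_g$ whose complement is a collar of the boundary. Let
$X\subset\C$ be the preimage of $\Gamma$. Every component of $\C\setminus X$
contains real points.

For a real differential $\theta$ with only real poles, the form $\re\theta$ is
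$\si$-invariant and descends to the interior of $S$. Suppose that its integrals
over all the $\gamma_j$ vanish. Then it has a $\si$-invariant primitive on
$\C\setminus\C_\si$. By invariance this primitive extends across $\C_\si$ away
from the poles, so all periods of $\theta$ are purely imaginary. It therefore
suffices to make these $g$ integrals vanish.

For each $j$ we choose a continuous function $\phi_j$ on $X$, with
$\phi_j\circ\si=\overline{\phi_j}$ and with support over $\gamma_j$ away from
the vertex, such that
\[
h_j(t)=\int_{\gamma_j}\re\bigl(e^{t\phi_j}\theta_0\bigr)
\qquad\text{satisfies}\qquad h_j(-1)<0<h_j(1).
\]
To construct it, write $\theta_0=e^{b(y)}dy$ along a lift of $\gamma_j$, where
$y\in[0,1]$ and $b$ is continuous. Take disjoint closed intervals
$B_\pm\subset(0,1)$ and nonzero bump functions $\beta_\pm\ge0$ supported in
them. Let $\im\phi_j$ be equal to $-\im b$ on $B_+$, to $\im b-\pi$ on $B_-$,
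and to zero near the ends. Let $\re\phi_j=\lambda(\beta_+-\beta_-)$. Then
$h_j(\pm1)\to\pm\infty$ as $\lambda\to+\infty$, so a large $\lambda$ will do.

By (M) we can approximate $\phi_j$ on $X$ by a function in $H^0(\cO(D))$, where
$D$ is effective, is supported on $\C_\si$, and has degree greater than $2g-2$.
These spaces form a vector bundle as $D$ varies, so we may move $D$ slightly to
a sum of distinct real points. Averaging the function with its conjugate, we
get a real function $\psi_j$ with simple real poles which is as close to
$\phi_j$ on $X$ as we wish. We arrange that the polar sets of the $\psi_j$ are
disjoint from one another and from the support of $\dv\theta_0$.

Now put
\[
R_m(y)=\prod_{l=1}^m\frac{1+c_ly}{1-c_ly},\qquad c_l=\frac{l}{m(m+1)},
\qquad\theta_t=\theta_0\prod_{j=1}^gR_m(t_j\psi_j),
\]
where $t\in[-1,1]^g$. The numbers $c_l$ are distinct, their sum is $\frac12$,
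and their maximum tends to zero as $m\to\infty$. By the observation above, for
large $m$ and all $t$ the zeros and poles of $\theta_t$ are real and simple,
and include those of $\theta_0$. Also $R_m(y)\to e^y$ locally uniformly.

Hence, if the approximations are close enough and $m$ is large, the continuous
function $t\mapsto\int_{\gamma_j}\re\theta_t$ is uniformly close to $h_j(t_j)$.
It is then negative on the face $t_j=-1$ and positive on the face $t_j=1$. By
the Poincar\'e--Miranda theorem these $g$ functions have a common zero $t$, and
we take $\theta=\theta_t$.
\end{proof}

\begin{proposition}\label{pr:function}
There is a nonconstant real meromorphic function $f$ on $\C$ whose zeros, poles
and critical points are all real and simple.
\end{proposition}

\begin{proof}
Given real points $x_i$ and real numbers $r_i$ with sum zero, there is a unique
differential with at most simple poles, residue divisor $\sum r_ix_i$ and
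purely imaginary periods. It is real by uniqueness. Away from the poles it
depends continuously on the data, also when some of the points merge.

The differential $\theta$ of Proposition~\ref{pr:form} is of this kind. Let it
have $s$ poles. Its $2g-2+s$ simple real zeros persist under small changes of
the data. First make the residues rational, and then move the poles according
to Lemma~\ref{lm:move}(2). A positive integer multiple of the new residue
divisor is then a principal divisor $\sum m_ix_i$. Split it by
Lemma~\ref{lm:move}(1), and let $f$ be a real function with the resulting
divisor.

The differential $df/f$ has purely imaginary periods. By continuity it has
$2g-2+s$ distinct real zeros away from the clusters into which the $x_i$ have
split. Rolle's theorem, applied to $f$ or to $1/f$, gives $|m_i|-1$ further
real critical points in the $i$-th cluster. We have found
$2g-2+\sum|m_i|=2g-2+2\deg f$ distinct real critical points. By the
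Riemann--Hurwitz formula there are no others, and all of them are simple.
\end{proof}

\begin{lemma}\label{lm:split}
Let $V\subset H^0(\C,L)$ be a real series whose Wronskian has only real zeros,
and let $x_1,\dots,x_k$ be the multiple ones. Suppose that every nonzero
element of $V$ has order less than $M$ at each $x_j$, and that
$\deg L\ge2g-1+kM$. Then $L$ carries a maximally inflected series of the same
dimension.
\end{lemma}

\begin{proof}
Suppose $k\ge1$. Choose a real basis $e_1,\dots,e_n$ with orders
$a_1<\dots<a_n$ at $x_1$, and let $i$ be the least index with $a_i>i-1$. By the
assumption on the degree, $L$ has a real section $s$ of order exactly $a_i-1$
at $x_1$ and of order at least $M$ at $x_2,\dots,x_k$. Replace $e_i$ by
$e_i+ts$, where $t\ne0$ is small and real.

The vanishing sequences at $x_2,\dots,x_k$ do not change. The order of the
Wronskian at $x_1$ drops by exactly one. A single simple zero therefore splits
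off from $x_1$, and it is real by symmetry. The other simple zeros stay simple
and real. The hypotheses still hold, so we can repeat this step until no
multiple zero is left.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:exist}]
Take $f$ from Proposition~\ref{pr:function}. There is an interval $\Delta$
around $0$ over which every fibre of $f$ consists of $\deg f$ distinct real
points.

Let $e\ge n$. The polynomials of degree less than $n$ form a series in
$H^0(\cP^1,\cO(e))$ whose only flattening point is $\infty$.
Lemma~\ref{lm:split}, with $k=1$ and $M=e+1$, gives a maximally inflected
series $U\subset H^0(\cP^1,\cO(e))$ of dimension $n$. After a real M\"obius
transformation all its flattening points lie in $\Delta$.

The flattening points of $f^*U$ are of two kinds. The preimages of the
flattening points of $U$ are real and simple. The critical points of $f$ are
real, and the vanishing sequence there is $0,2,\dots,2n-2$. Their number does
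not depend on $e$. For large $e$, Lemma~\ref{lm:split} with $M=2n-1$ therefore
gives a maximally inflected series on $L_0=f^*\cO(e)$. We may assume that
$\deg L_0\ge2g+n$.

Suppose that a bundle $L$ of degree at least $2g+n$ carries a maximally
inflected series $V$, and let $x$ be a real point. Regard $V$ as a series in
$L(x)$. Its Wronskian then has only real zeros, and $x$ is the only multiple
one. The orders at $x$ are at most $n+1$. By Lemma~\ref{lm:split} with $M=n+2$,
the bundle $L(x)$ also carries a maximally inflected series. By induction so
does $L_0(D)$, for every effective $D$ supported on $\C_\si$. By (S), every
real line bundle of large degree has this form.

A base point would be a zero of the Wronskian of order at least $n\ge2$, so
there is none. Finally, the maximally inflected series form an open subset of
the real Grassmannian. Being nonempty, this subset is Zariski dense in the
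complex Grassmannian. For very ample $L$, a general pencil has distinct
critical values and a general series with $n\ge4$ defines an embedding. This
proves the last assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:example}]
Let $\C$ be the curve $y^2=p(x)$, where the real polynomial $p$ has degree
$2g+2$, has distinct real roots, and satisfies $p(0)>0$. Put
$f=x^2/(x-\sqrt{-1})^2$. Its $2g+6$ critical points are the $2g+2$ ramification
points of $x$, the two points over $x=0$, and the two points over
$x=\sqrt{-1}$. Only the last two are non-real. The critical set is not
$\si$-invariant, so no M\"obius transformation makes $f$ real.
\end{proof}

\section{Remarks and problems}\label{sc:remarks}

\noindent I. Equality in Theorem~\ref{th:main} does not force the flattening
points to be real. Consider a real plane cubic with a node having two real
branches. Here $N=3$. The loop has secant weight $2$ and the real flex has
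weight $1$, while the other two flexes are not real. Thus the hypothesis of the
theorem is strictly weaker than that of Corollary~\ref{cor:flat}. The
disjointness of the arcs cannot be omitted even for rational functions; see
\cite{EGSV}.

\medskip
\noindent II. By Theorem~\ref{th:main}, the total weight of a non-real series
is at most $N-1$. In genus zero this value is attained by
$x^2/(x-\sqrt{-1})^2$. In positive genus Proposition~\ref{pr:example} gives
only $N-2$, and we have not closed this gap.

\begin{problem}
Is there, for each $g\ge1$, a meromorphic function on a real curve of genus $g$
with exactly one non-real critical point, counted with multiplicity?
\end{problem}

\medskip
\noindent III. The proof of Theorem~\ref{th:exist} relies on approximation and
gives no estimate for $d_0$.

\begin{problem}
Estimate, in terms of the conformal geometry of $\C/\si$, the least degree of a
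meromorphic function on $(\C,\si)$ with only real critical points.
\end{problem}

\end{document}
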